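\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Yg}{{\mathcal Y}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ax}{\la x\ra}
\newcommand{\az}{\la z\ra}
\newcommand{\lam}{\lambda}
\newcommand{\w}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\vt}{\vartheta}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}

\title{Wave Operators for Schr\"odinger Operators with Threshold
Singularities: Bounds Uniform in the Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
We estimate the wave operators of $-\Delta+V$ on $\R^m$, $m\geq3$, with
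no assumption at zero energy. For $1<p\leq2$ and $0\leq k\leq2$, their
norm in $W^{k,p}(\R^m)$ is bounded by a polynomial in a norm of $V$
alone. The same kind of bound holds in $L^1$ if $m\geq5$, and from $L^1$
to weak $L^1$ if $m=3,4$. No bound of this kind is possible for $p>2$.
For these $p$ we estimate the norm from above and below by Lebesgue norms
of the scattering eigenfunctions. This contains the known continuity for
$1<p<3$ when $m=3$ and for $1<p<m/2$ when $m\geq5$. The uniform bounds
come from unitarity and causality instead of expansions of the resolvent
at the threshold.
\end{abstract}

\section{Introduction}

Let $H=H_0+V$, $H_0=-\Delta$, act in $L^2(\R^m)$, $m\geq3$, where $V$ is
real and $|V(x)|\leq C\ax^{-\delta}$, $\delta>2$,
$\ax=(1+|x|^2)^{1/2}$. We recall two classical facts (\cite{Ag,Ku,RS}).
\begin{enumerate}
\item[(i)] Apart from finitely many eigenvalues in $(-\infty,0]$, all of
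finite multiplicity, the spectrum of $H$ is absolutely continuous and
fills $[0,\infty)$.
\item[(ii)] The strong limits
$W_\pm=\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}$ are isometries onto the
absolutely continuous subspace, and
\begin{equation}\label{inter}
f(H)P_{ac}(H)=W_\pm f(H_0)W_\pm^* .
\end{equation}
\end{enumerate}
In terms of the scattering eigenfunctions $\ph_\pm(x,\xi)$ of $H$,
\[
W_\pm u(x)=(2\pi)^{-m}\int\ph_\pm(x,\xi)\hat u(\xi)d\xi,\qquad
\hat u(\xi)={\mathcal F}u(\xi)=\int e^{-ix\xi}u(x)dx .
\]

If zero is neither an eigenvalue nor a resonance, $W_\pm$ are bounded in
every $L^p$ under suitable conditions on $V$ (\cite{Y95,Y06,FY,BS}). When
it is, Yajima \cite{Y15} proved boundedness in $W^{k,p}$, $0\leq k\leq2$,
for $1<p<3$ if $m=3$ and for $1<p<m/2$ if $m\geq5$. Goldberg and Green
\cite{GG} added $p=1$ for $m\geq5$, and showed that vanishing moments of
the eigenfunctions enlarge the range. Yajima proved that these conditions
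are necessary \cite{Y16a}, and treated the end points for $m=3$
\cite{Y16b} and resonances for $m=4$ \cite{Y22}. Recently Cheng, Miao and
Yao \cite{CMY} settled the remaining questions on $L^1$ and $L^\infty$. In
particular, a resonance destroys the $L^1$ bound for $m=3$ (\cite{Y16b})
and for $m=4$ (\cite{CMY}).

These results deal with one potential at a time. They rest on expansions
of the resolvent at zero, whose constants degenerate when an eigenvalue or
a resonance is close to the threshold without lying on it. The closest
quantitative result is that of Beceanu and Schlag \cite{BS} for $m=3$ and
regular threshold. Their bound is a polynomial in a norm of $V$ and in
$\sup_{\lam}\|(1+(H_0-\lam^2-i0)^{-1}V)^{-1}\|$, and the second quantity
is not controlled by the first. We show here that for $p\leq2$ no
spectral quantity is needed at all, and we identify the one that is
needed for $p>2$.

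Let $m_*=(m-1)/(m-2)$, and fix $\delta>m+3$ and $\sigma>1/m_*$. We assume
that
\begin{equation}\label{M}
M=M(V)=1+\|\ax^\delta V\|_\infty
+\|{\mathcal F}(\ax^{2\sigma}V)\|_{m_*}<\infty .
\end{equation}
The hypotheses of \cite{Y15} imply this. Fix also
$0<\ep<\frac14\min(1,\delta-m-3)$, put $\gamma=\frac m2+\ep$, and define
\[
K_q=K_q(V)=\Big(\int_{\R^m}\|\ax^{-\gamma}\ph_-(\cdot,\xi)\|_2^q\,
\frac{d\xi}{\la\xi\ra^{m+1}}\Big)^{1/q}\in(0,\infty].
\]
We write $\|\cdot\|_{p\to p}$ for the operator norm in $L^p(\R^m)$.

\begin{theorem}\label{main}
Let $m\geq3$, let $V$ be real and satisfy \eqref{M}, and let
$0\leq k\leq2$. The following hold with constants $C$, $N$ that depend
only on $m,\delta,\sigma,\ep,p,q$.
\begin{enumerate}
\item[{\rm(1)}] If $1<p\leq2$, then
\[
\|W_\pm u\|_{W^{k,p}}\leq CM^N\|u\|_{W^{k,p}},\qquad u\in W^{k,p}\cap L^2 .
\]
Moreover, for $u\in L^1\cap L^2$,
\[
\|W_\pm u\|_{1}\leq CM^N\|u\|_1\ \ (m\geq5),\qquad
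\|W_\pm u\|_{L^{1,\infty}}\leq CM^N\|u\|_1\ \ (m=3,4).
\]
\item[{\rm(2)}] If $2<p<q<\infty$, then
\[
K_p\leq CM^N(1+\|W_\pm\|_{p\to p}),\qquad
\|W_\pm u\|_{W^{k,p}}\leq C(M+K_q)^N\|u\|_{W^{k,p}} .
\]
For every $V$, $K_q$ is finite if $m=3$ and $q<3$, or if $m\geq5$ and
$q<m/2$.
\item[{\rm(3)}] If zero is an eigenvalue of $H$ and $p>2$, the $L^p$
norms of the wave operators for $H_0+gV$ tend to infinity as $g\uparrow1$.
\end{enumerate}
\end{theorem}

Statements (1) and (2) contain the boundedness theorem of \cite{Y15}. To
our knowledge, the weak type estimate in the presence of a resonance is
new even for a single $V$. Potentials in $C_0^\infty$ with a zero
eigenvalue, or with a resonance when $m=3,4$, are given by
$V=\Delta\psi/\psi$ with $\psi=x_1\eta$ or $\psi=\eta$. Here $\eta>0$ is
smooth and radial, and equals $|x|^{-m}$ or $|x|^{2-m}$ respectively for
large $|x|$. With \cite{Y16b,CMY}, the theorem therefore gives the exact
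range of uniformity.

\begin{corollary}
The norm $\|W_\pm\|_{p\to p}$ is bounded by a nondecreasing function of
$M(V)$ if and only if $1<p\leq2$, or $p=1$ and $m\geq5$.
\end{corollary}

We do not determine the best $N$, and we do not claim that the condition
$\delta>m+3$ is optimal.

The proof of (1) has three parts. First, unitarity and an exterior
estimate bound $\ph_-$ in $L^2$ of the energy, for each direction
separately. For the exterior estimate we adapt the spherical energy method
of Cardoso--Vodev \cite{CV} and Datchev \cite{Da}; see also \cite{RT}.
Second, this shows that the scattering amplitude has uniformly bounded
variation, although it is not uniformly continuous. Third, scattering is
causal, an idea that goes back to Wigner \cite{Wi} and Lax--Phillips
\cite{LP}. Hardy's inequality for $H^1$ turns bounded variation and
causality into an $L^1$ bound for the kernel. The treatment of high
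energies follows \cite{Y06,FY}, and the use of the weighted Hilbert
transform in Section \ref{s53} follows \cite{Y15}.

We prove (3) at once. Put $H_g=H_0+gV=gH+(1-g)H_0$, $0<g<1$. The form of
$H$ is negative definite on the range of $1_{(-\infty,0]}(H_g)$. Hence this
projection has rank at most that of $1_{(-\infty,0)}(H)$, and by
perturbation theory it converges to $1_{(-\infty,0)}(H)$ as $g\uparrow1$.
Suppose that the $L^p$ norms stay bounded along a sequence. Then
\eqref{inter} and the free dispersive estimate give in the limit
\[
\|e^{-itH}1_{[0,\infty)}(H)u\|_p\leq C|t|^{-m(1/2-1/p)}\|u\|_{p'} .
\]
So $e^{-itH}1_{[0,\infty)}(H)\to0$ weakly, and zero is not an eigenvalue.

In (1) and (2) it suffices to take $k=0$. Indeed, for $1<p<\infty$ we have
$\|u\|_{W^{2,p}}\leq C(M\|u\|_p+\|Hu\|_p)$ and $HW_\pm=W_\pm H_0$, which
gives $k=2$, and interpolation gives the rest. Since
$W_+u=\overline{W_-\bar u}$, we study only $W=W_-$ and $\ph=\ph_-$.

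We write $A\les B$, or $A=O(B)$, for $A\leq CM^NB$ with $C,N$ as in the
theorem. Further, $L^2_s=\ax^{-s}L^2$, $(u,w)=\int uw\,dx$ is the
\emph{bilinear} pairing, $\Sigma$ is the unit sphere, $\hat x=x/|x|$,
$\tau_+=\max(\tau,0)$, $\vt=\lam\pa_\lam$ and $\ell=\la\log\lam\ra$. The
function $\zeta$ is smooth and nonincreasing, with $\zeta=1$ on $[0,1]$
and $\zeta=0$ on $[2,\infty)$.

\section{Reduction to low energies}

\subsection{Stationary formula and Born terms}

For $\lam>0$ let $G_0(\lam)=(H_0-\lam^2-i0)^{-1}$ and
$G(\lam)=(H-\lam^2-i0)^{-1}$. Write $V=Uv^2$ with $v=|V|^{1/2}$ and
$U^2=1$, and put
\[
P=(1+G_0V)^{-1},\qquad Q=(U+vG_0v)^{-1}=U-UvGvU,\qquad T=VP=vQv .
\]
The operators $G,Q,T$ are symmetric for $(\cdot,\cdot)$. With
$e_\w=e^{i\lam\w\cdot x}$ we have $\ph(\cdot,\lam\w)=Pe_\w=e_\w-GVe_\w$.

Let $J(x)=(2\pi)^{-m}\int_\Sigma e^{i\w\cdot x}d\w$, and let
${\mathcal E}(\lam)$ be convolution with $\lam^{m-1}J(\lam x)$. The
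stationary formula $W=1-\int_0^\infty GV{\mathcal E}\,d\lam$ (\cite{Ku})
gives, for $n\geq1$,
\begin{gather*}
W=1+\sum_{i=1}^n(-1)^i\Omega_i+Z^{(n)},\qquad
\Omega_i=\int_0^\infty(G_0V)^i{\mathcal E}\,d\lam,\\
Z^{(n)}=(-1)^{n+1}\int_0^\infty G_0V(G_0V)^nP{\mathcal E}\,d\lam .
\end{gather*}
The Born terms are covered by the following result of Yajima
(\cite{Y95}; see \cite[Section 2.2]{FY}).

\begin{lemma}\label{born}
For $m\geq3$, $\sigma>1/m_*$ and $1\leq p\leq\infty$,
\[
\|\Omega_i\|_{p\to p}\leq(C\|{\mathcal F}(\ax^{2\sigma}V)\|_{m_*})^i,
\qquad i=1,2,\dots.
\]
\end{lemma}

Agmon's estimate $\|G_0(\lam)\|_{L^2_1\to L^2_{-1}}\leq C/\lam$ gives
$\|vG_0v\|\leq CM/\lam$. Replace $V$ by $L^{-2}V(x/L)$ with $L=2CM$. This
conjugates $W$ and $\Omega_i$ by a dilation. It changes
$\|\ax^\delta V\|_\infty$ and $K_q$ by factors between $M^{-N}$ and $M^N$.
After enlarging $M$ to a power of itself, we may thus assume that
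\begin{equation}\label{norm}
|V|\leq M\ax^{-\delta},\qquad \|\Omega_i\|_{p\to p}\les1,\qquad
\|Q(\lam)\|\leq2\ \text{ for }\lam\geq1 .
\end{equation}

Choose $\chi\in C_0^\infty((\frac12,2))$ with $\sum_\mu\chi(\lam/\mu)=1$,
where $\mu$ always runs over powers of $2$. Put
$Z^{(n)}_\mu=Z^{(n)}\chi(|D|/\mu)$. The multiplier
$\sum_{\mu\leq1}\chi(|D|/\mu)$ is bounded in every $L^p$. By Lemma
\ref{born}, it is enough to estimate $\sum_{\mu>1}Z^{(n)}_\mu$ and
$\sum_{\mu\leq1}Z^{(n)}_\mu$, with any convenient $n$ in each sum. The sums
converge strongly in $L^2$, so by Fatou's lemma we need only uniform bounds
for their finite sections.

\subsection{The free kernels}

We collect some properties of Hankel functions. The convolution kernel of
$G_0$ is $G_0(\lam,x)=\lam^{m-2}e^{i\lam|x|}a(\lam|x|)$, where
\[
|(\rho\pa_\rho)^ja(\rho)|\leq C_j\alpha(\rho),\qquad
\alpha(\rho)=\rho^{2-m}\la\rho\ra^{\frac{m-3}2}.
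\]
We can write $J=J_++J_-$ with $J_\pm(x)=e^{\pm i|x|}b_\pm(|x|)$, where
$J_\pm=J/2$ near $0$ and
$|b_\pm^{(j)}(\rho)|\leq C_j\la\rho\ra^{-\frac{m-1}2-j}$. If $m=3,4$, then on
$(0,\infty)$
\begin{equation}\label{lead}
a=c\rho^{-\frac{m-1}2}+O(\rho^{-\frac{m+1}2}),\qquad
b_\pm=c_\pm\rho^{-\frac{m-1}2}+O(\rho^{-\frac{m+1}2}),
\end{equation}
and the same holds after applying $(\rho\pa_\rho)^j$. If $m=3$, then
$a=c/\rho$, and we take $b_\pm=c_\pm/\rho$ for $\rho\geq1$.

Put $r=|x|$ and $w_j(r)=r^{2-m}+r^{j-\frac{m-3}2}$. Then
\begin{equation}\label{k1}
|\vt^jG_0(\lam,x)|\leq C_j\la\lam\ra^{j+m}w_j(r).
\end{equation}
The derivative $\pa_\lam G_0(\lam,x)$ is $\lam/2\pi$ times the kernel in
dimension $m-2$. This gives, for $\lam\leq4$ and $j\geq1$,
\begin{gather}
\pa_\lam G_0(\lam,x)=\beta(\lam)+O(\lam(r^{2-m}+r)),\qquad
\beta=\begin{cases}i/4\pi,&m=3,\\ -\lam\log\lam/4\pi^2,&m=4,\\
0,&m\geq5,\end{cases}\label{k2}\\
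\vt^jG_0(\lam,x)=\beta_0\lam+O(\lam^2\ell\,w_j(r)),\label{k3}
\end{gather}
where $\beta_0=i/4\pi$ if $m=3$ and $\beta_0=0$ otherwise.

Let $d$ be the integer part of $(m+3)/2$, and let $\Yg_j=L^2_{-\gamma-j}$
for $0\leq j\leq d$.

\begin{lemma}\label{map}
If $i+j\leq d$ and $|k(x)|\leq w_i(|x|)$, the operator $u\mapsto k*(Vu)$
maps $\Yg_j$ to $\Yg_i$ with norm $\les1$. A product of $m+1$ such
operators, whose indices $i$ add up to at most $d-j$, maps $\Yg_j$ to
$\ax^3L^\infty$ with norm $\les1$.
\end{lemma}
\begin{proof}
We have $V\Yg_j\subset L^2_{i+3/2+\ep}$. The part of $k$ in $|x|>1$ is
Hilbert--Schmidt from this space to $\Yg_i$, and by Schwarz' inequality it
maps this space to $\ax^3L^\infty$. The part in $|x|\leq1$ maps $L^{q_1}$ to
$L^{q_2}$ whenever $0\leq1/q_1-1/q_2\leq1/m$. Since
$\ax^3V\in L^1\cap L^\infty$, both statements follow.
\end{proof}

The identity $P=1-G_0V+G_0vQvG_0V$, with Lemma \ref{map} for $\lam\leq4$
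and Agmon's estimate for $\lam\geq1$, gives
\begin{equation}\label{PQ}
\|P\|_{\Yg_j\to\Yg_j}\les1+\|Q\|,\qquad \vt P=-P(\vt G_0)VP .
\end{equation}

\subsection{The high energy part}

Define
\[
E_y^\pm(\lam,z)=\la\lam y\ra^{\frac{m-1}2}e^{\mp i\lam|y|}J_\pm(\lam(z-y)).
\]
Then $|\vt^jE_y^\pm|\leq C\la\lam z\ra^j\la\lam y\ra^{\frac{m-1}2}
\la\lam(z-y)\ra^{-\frac{m-1}2}$. Hence
$\|\vt^jE_y^\pm\|_{\Yg_j}\leq C\la\lam\ra^j$, uniformly in $y$.

\begin{lemma}\label{smooth}
Let $n\geq m+1$. Suppose that for $0\leq j\leq d$, all $y$ and
$\mu/2\leq\lam\leq2\mu$,
\[
\|\vt^j\{(G_0V)^{n-m-1}PE_y^\pm\}\|_{\Yg_j}\leq A(\lam),
\]
and put $A_\mu=\int_{1/2}^2A(\mu\lam)d\lam$. Then, with $N_0$ depending
only on $m$,
\[
\|Z^{(n)}_\mu\|_{p\to p}\les\begin{cases}
A_\mu\mu^{N_0},&\mu\geq1,\ 1\leq p\leq\infty,\\
A_\mu(\mu^{m-2}+\mu^{m/p}),&\mu\leq1,\ p>m/(m-2).\end{cases}
\]
\end{lemma}
\begin{proof}
Let $F^\pm=V(G_0V)^nPE_y^\pm$. By \eqref{k1} and Lemma \ref{map},
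$|\vt^jF^\pm(\lam,z)|\les\la\lam\ra^{N_1}A(\lam)\az^{3-\delta}$ with
$N_1=N_1(m)$. Up to sign, the kernel of $Z^{(n)}_\mu$ is
\[
\sum_\pm\iint\chi(\lam/\mu)\lam^{2m-3}\la\lam y\ra^{-\frac{m-1}2}
e^{i\lam(|x-z|\pm|y|)}a(\lam|x-z|)F^\pm(\lam,z)\,d\lam\,dz .
\]
Put $X=\mu|x-z|$ and $Y=\mu|y|$. Integrating by parts $d$ times, we bound
the kernel by
\[
\la\mu\ra^{N_1}A_\mu\,\mu^{2m-2}\int\az^{3-\delta}\alpha(X)
\la Y\ra^{-\frac{m-1}2}\la X-Y\ra^{-d}dz .
\]
Since $d>(m+1)/2$, Schur's test shows that the part $X\geq1$ has norm
$\les\la\mu\ra^{N_1}A_\mu\mu^{m-2}$. The part $X\leq1$ is at most
$\la\mu\ra^{N_1}A_\mu\mu^mf(x)\la Y\ra^{-m-1/2}$, where $f$ is the
convolution of $\ax^{3-\delta}$ with $|x|^{2-m}1_{|x|\leq1/\mu}$. In both
cases of the lemma $\|f\|_p\leq C$. So this part has norm
$\les\la\mu\ra^{N_1}A_\mu\mu^{m/p}$.
\end{proof}

Let $\lam\geq1$. By \eqref{norm}, \eqref{k1} and \eqref{PQ},
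$\|\vt^j(PE_y^\pm)\|_{\Yg_j}$ is bounded by a fixed power of $\lam$. When
$\vt^j$ is applied to $(G_0V)^{n-m-1}$, at least $n-m-1-d$ factors $G_0V$
are left undifferentiated, and each has norm $\les1/\lam$. For large
$n=n(m)$ we may therefore take $A(\lam)\les\lam^{-N_0-1}$. Thus
\[
\sum_{\mu>1}\|Z^{(n)}_\mu\|_{p\to p}\les1,\qquad1\leq p\leq\infty .
\]
From now on $\mu\leq1$ and $0<\lam\leq4$.

\section{Preliminaries}

\subsection{Two lemmas from harmonic analysis}

\begin{lemma}\label{hardy}
Let $f$ be absolutely continuous and supported in $[\frac12,2]$, and let
$k(\tau)=\int e^{i\lam\tau}f(\lam)d\lam$. If $|k(\tau)|\leq A\la\tau\ra^{-2}$
for $\tau\geq0$, then
\[
\int_{|\tau|>R}|k(\tau)|d\tau\leq C(\|f'\|_1+AR^{-1/2}),\qquad R\geq1 .
\]
\end{lemma}
\begin{proof}
Only $\tau<-R$ needs proof. As $|k|\leq C\|f'\|_1$, we may assume
$R\geq8$. Let $0\leq t<1$. The Fourier coefficients of $e^{it\lam}f'(\lam)$
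on $[0,2\pi]$ are $c_n=(2\pi i)^{-1}(t-n)k(t-n)$, so $|c_n|\leq CA/|n|$ for
$n<0$. Subtract from this function its de la Vall\'ee Poussin mean of order
$n_0=[R/4]$. The difference has $L^1$ norm at most $C\|f'\|_1$. Its
coefficients vanish for $|n|\leq n_0$, equal $c_n$ for $|n|\geq2n_0$, and
never exceed $|c_n|$. Hence its part with negative frequencies has $L^2$
norm at most $CAR^{-1/2}$, and the remaining part lies in $H^1$. Hardy's
inequality $\sum_{n\geq0}|\hat g(n)|/(n+1)\leq C\|g\|_1$, $g\in H^1$
(\cite{Du}), gives
\[
\sum_{n\geq2n_0}|k(t-n)|\leq C(\|f'\|_1+AR^{-1/2}).
\]
Now integrate in $t$.
\end{proof}

\begin{lemma}\label{weak}
Let $I$ be a bounded interval and $C_I(E)=v1_I(H)(H-E-i0)^{-1}v$. Then
\[
|\{E\in I,\ E>0:\|C_I(E)\|>t\}|\leq Ct^{-1}{\rm Tr}\,(v1_I(H)v).
\]
\end{lemma}
\begin{proof}
The set function $B\mapsto v1_{B\cap I}(H)v$ is a positive operator
measure. As a measure with values in the Hilbert--Schmidt class, its total
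variation is at most ${\rm Tr}\,(v1_I(H)v)$. Its Cauchy transform at height
$\eta>0$ is a constant times the Riesz projection of its Poisson integral.
The Riesz projection is of weak type $(1,1)$ on Hilbert space valued
functions (\cite{Gr}). Let $\eta\to0$ and use Fatou's lemma.
\end{proof}

\subsection{Scattering eigenfunctions}

The Feynman--Kac formula gives
\begin{equation}\label{heat}
0\leq e^{-H/M}(x,y)\leq e\cdot e^{-H_0/M}(x,y).
\end{equation}
Hence $\|w1_{[-16,16]}(H)\|_{HS}\les\|w\|_2$ for every function $w$. By the
eigenfunction expansion,
\begin{equation}\label{planch}
\int_{|\xi|^2\in I}\|w\ph(\cdot,\xi)\|_2^2d\xi=(2\pi)^m\|w1_I(H)\|_{HS}^2,
\qquad I\subset(0,\infty).
\end{equation}
This bounds an average over the directions of $\xi$. We need a bound for
each direction. Put
\[
\Phi(\lam)=\sup_{\w\in\Sigma}\|\ph(\cdot,\lam\w)\|_{\Yg_0}.
\]

\begin{proposition}\label{Phi}
$\int_0^4\Phi(\lam)^2\lam^{m-1}d\lam\les1$.
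\end{proposition}
\begin{proof}
Let $g\in C_0^\infty$ with $\|g\|_{L^2_\gamma}=1$, and put $u=G(\lam)g$ and
$h=g-Vu$. Then $u=G_0h$ and $\hat h(\lam\w)=(\ph(\cdot,-\lam\w),g)$. Let $B$
be the $L^2(\Sigma)$ norm of $\hat h(\lam\,\cdot)$. We shall prove
\begin{equation}\label{direct}
\sup_\w|\hat h(\lam\w)|\les B+\lam^{-\frac{m-3}2}.
\end{equation}
Taking the supremum over $g$ gives
$\Phi^2\les\int_\Sigma\|\ph(\cdot,\lam\w)\|_{\Yg_0}^2d\w+\lam^{3-m}$. The
proposition then follows from \eqref{planch}.

Let $R=C_0M/\lam$ with a large constant $C_0$. Define
\[
\rho(r)=\frac{r^2}{1+r^2/R^2},\qquad
\Pi(r)=M^2\int_0^rt^3\la t\ra^{-2\delta}dt,\qquad
\Theta=\frac{\zeta(r/R)\Pi}{\rho}.
\]
Then $0<\rho'\leq2\rho/r$ and $\rho^2/\rho'=r^3/2$. The function
$(\rho\Theta)'-\Pi'$ vanishes for $r\leq R$. For $r\geq R$ its modulus is at
most $CM^2(r^{-3}+R^{-1}1_{r\leq2R})$, whereas
$\lam^2\rho'\geq C_0^2M^2R^2/2r^3$. For large $C_0$ we therefore have
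\begin{equation}\label{wt}
(\rho(\Theta+\lam^2))'-\Pi'\geq\tfrac12\lam^2\rho' .
\end{equation}
Let $\eta$ solve $\eta''=\Theta\eta$ with $\eta=1$ for $r\geq2R$. Then
$\eta\geq1$ and $\eta'\leq0$.

Consider the $L^2(\Sigma)$-valued functions
$\psi=\eta^{-1}r^{\frac{m-1}2}u(r\,\cdot)$ and
$\tilde g=r^{\frac{m-1}2}g(r\,\cdot)$. With
$\Lambda=-\Delta_\Sigma+\frac14(m-1)(m-3)\geq0$, we have
\[
\psi''+(\Theta+\lam^2-r^{-2}\Lambda)\psi
=-2\eta^{-1}\eta'\psi'+V\psi-\eta^{-1}\tilde g .
\]
Since $u\in H^2_{loc}$, the energy
$F=\|\psi'\|^2+(\Theta+\lam^2)\|\psi\|^2-r^{-2}\la\Lambda\psi,\psi\ra$ is
locally absolutely continuous, and
\begin{align*}
(\rho F)'={}&(\rho'-4\rho\eta'/\eta)\|\psi'\|^2
+(\rho(\Theta+\lam^2))'\|\psi\|^2
+(2\rho/r-\rho')r^{-2}\la\Lambda\psi,\psi\ra\\
&+2\rho\,{\rm Re}\,\la V\psi-\eta^{-1}\tilde g,\psi'\ra\\
\geq{}&(\rho(\Theta+\lam^2))'\|\psi\|^2
-\tfrac12r^3\|V\psi-\eta^{-1}\tilde g\|^2
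\geq\tfrac12\lam^2\rho'\|\psi\|^2-r^3\|\tilde g\|^2 .
\end{align*}
The last step uses \eqref{wt}.

As $u\in C^1$, we have $\rho F\to0$ when $r\to0$. The outgoing asymptotics
of $u=G_0h$ (\cite{AH}) give
\[
\lim_{t\to\infty}\frac1t\int_{|x|<t}(|\pa_ru|^2+\lam^2|u|^2)dx
=c_m\lam^{m-1}B^2 .
\]
Hence $\liminf_{r\to\infty}\rho F\leq CR^2\lam^{m-1}B^2$. We integrate the
inequality for $(\rho F)'$ and use $\gamma>3/2$. This yields
\begin{equation}\label{ext}
\||x|^{-3/2}u\|_{L^2(|x|>2R)}\les\lam^{\frac{m-1}2}B+\lam .
\end{equation}

Let $\theta=\zeta(|x|/2R)$. Since $(e_{-\w},(\Delta+\lam^2)\theta u)=0$,
\[
\hat h(\lam\w)=-([\Delta,\theta]e_{-\w},u)+((1-\theta)e_{-\w},g-Vu).
\]
The function $[\Delta,\theta]e_{-\w}$ is $O(\lam^2)$ and is supported in
$2R\leq|x|\leq4R$. Also $|x|^{3/2}V\in L^2$ and $\|g\|_1\leq C$. Thus
$|\hat h(\lam\w)|$ is $\les1$ plus $\lam^{-\frac{m-1}2}$ times the left
side of \eqref{ext}. This proves \eqref{direct}.
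\end{proof}

Let $\Gamma g=\int_\Sigma e_\w g(\w)d\w$, and let $\bar e$ be the mean of
$e_\w$ over $\Sigma$, which is a real function. Since
${\rm Im}\,vG_0v=c\lam^{m-2}v\Gamma\Gamma^*v$ with $c>0$, we have the optical
theorem $Q^*-Q=2ic\lam^{m-2}Qv\Gamma(Qv\Gamma)^*$. We take its norm, and
its quadratic form on $v\bar e$. This gives
\begin{equation}\label{opt}
\lam^{m-2}\|Qv\Gamma\|^2\leq C\|Q\|,\qquad
\lam^{m-2}|(\bar e,T\bar e)|\leq C .
\end{equation}

\subsection{Variation of the scattering amplitude}

Define
\[
S(\lam,\w,\w')=\lam^{m-2}(Ve_{-\w},G(\lam)Ve_{\w'}).
\]
Let $S_0(\lam)$ be the mean of $S$ over $\Sigma\times\Sigma$ if $m=3,4$, and
let $S_0=0$ if $m\geq5$. Put $S_1=S-S_0$.

\begin{proposition}\label{BV}
Uniformly in $\w,\w'$, for $i=0,1$ and $\mu\leq1$,
\[
\sup_{\lam\leq4}|S_i|+\int_0^4|\pa_\lam S_i|d\lam\les1,\qquad
\int_{1/2}^2|S_1(\mu\lam)|d\lam\les\mu^{1/2}.
\]
\end{proposition}
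\begin{proof}
We have $S=\lam^{m-2}\hat V(\lam(\w-\w'))-s$, where
$s=\lam^{m-2}(e_{-\w},Te_{\w'})$. The first term and its mean satisfy all
the required bounds. It remains to study $s$ and its mean
$s_*=\lam^{m-2}(\bar e,T\bar e)$.

Put $f=Te_{-\w}$, $g=Te_{\w'}$ and $t=(e_{-\w},Te_{\w'})$. The functions
$f,g$ are $O(\Phi)$ in $L^2_{m/2+2}$. So $t=O(\Phi)$, and $\int f\,dx$ and
$\int g\,dx$ both equal $t+O(\lam\Phi)$. By \eqref{PQ} and \eqref{k2},
\[
t'=(\pa_\lam e_{-\w},g)+(f,\pa_\lam e_{\w'})-(f,(\pa_\lam G_0)g)
=-\beta t^2+O(\Phi+\lam\Phi^2).
\]
With Proposition \ref{Phi}, this gives
\begin{equation}\label{ode}
\lam s'=(m-2)s-\lam^{3-m}\beta s^2+\lam h,\qquad\int_0^4|h|d\lam\les1 .
\end{equation}
The same computation shows that $s_*$ satisfies an equation of this form.

\emph{The case $m\geq5$.} Here $\beta=0$ and $|s|\les\lam^{m-2}\Phi$. By
Schwarz' inequality, $\int_0^4|s|d\lam/\lam\les1$ and
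$\int_{1/2}^2|s(\mu\lam)|d\lam\les\mu^{m/2-2}$. With \eqref{ode}, this
proves the proposition.

\emph{Reduction to $s_*$ for $m=3,4$.} By \eqref{opt}, $|s_*|\leq C$. The
difference $s_1=s-s_*$ is $O(\lam^{m-1}\Phi)$. Hence
$\int_{1/2}^2|s_1(\mu\lam)|d\lam\les\mu^{m/2-1}$. Subtracting the two
equations \eqref{ode}, we see that $|s_1'|$ is bounded by
$\ell\lam^{-1}(|s_1|+|s_1|^2)$ plus an integrable function. Proposition
\ref{Phi} then gives $\int_0^4(|s_1'|+|s_1|/\lam)d\lam\les1$. It remains to
bound the variation of $s_*$.

\emph{The case $m=3$.} The bounded function $z=is_*/4\pi$ satisfies
$\lam z'=z(1-z)+i\lam h/4\pi$. The function $L(z)=|z|/(|z|+|1-z|)$ is
Lipschitz and takes values in $[0,1]$. Its derivative along the vector
field $z(1-z)$ is $|z(1-z)|/(|z|+|1-z|)^2$. Integrating $\pa_\lam L(z(\lam))$,
we get $\int_0^4|z(1-z)|d\lam/\lam\les1$. Hence $\int_0^4|z'|d\lam\les1$.

\emph{The case $m=4$.} We use the variable $t=\log\lam$ and the intervals
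$I_n=[-n,1-n]$, $n\geq1$. The range $1\leq\lam\leq4$ is covered by
\eqref{ode}. We first construct a function $\tilde s(t)$, $t<0$, with
\begin{equation}\label{appr}
{\rm Var}\,\tilde s\les1,\qquad\int_{I_n}|s_*-\tilde s|dt\les e^{-n/4}.
\end{equation}

Let $A=U+vG_0(0)v$ and $\Pi=1_{(-1/2,1/2)}(A)$. On the range of $\Pi$ we
have $\|vG_0(0)vf\|>\|f\|/2$ for $f\neq0$. So the Cwikel--Lieb--Rozenblum
bound (\cite{RS}) gives $N_1:={\rm rank}\,\Pi\leq C\int V^2dx\les1$. The
expansion of the Hankel function gives
\[
Q^{-1}=A+B,\qquad B=B_0+O(\lam^3),\qquad B_0=\lam^2(B_1+B_2\log\lam),
\]
with constant operators $B_1,B_2=O(1)$. In particular $B=O(\lam^{7/4})$.

By Lemma \ref{weak} with $I=[-2,2]$, the inequality
$\|Q\|\leq\lam^{-9/4}$ holds on $I_n$ outside a set of $t$-measure
$O(e^{-n/4})$. Consider a point where it holds. From $AQ=1-BQ$ and
$QA=1-QB$ we see that $(1-\Pi)Q$ and $Q(1-\Pi)$ are $O(\lam^{-1/2})$. Hence
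$F=\Pi(A+B_0)\Pi$ satisfies $F\,\Pi Q\Pi=\Pi+O(\lam^{3/4})$. If $\lam$ is
smaller than a suitable $C^{-1}M^{-N}$, then $F$ is invertible on the range
of $\Pi$, and $F^{-1}\Pi=Q+O(\lam^{-3/2})$. Since $v\bar e=v+O(\lam)$ in
$L^2$,
\[
s_*=\lam^2(v,F^{-1}\Pi v)+O(\lam^{1/2}).
\]

Let $\tilde s$ be the first term on the right, with its real and imaginary
parts truncated at $\pm\sup|s_*|$. Put $\tilde s=0$ where $\det F=0$. The
second estimate in \eqref{appr} follows; for the larger $\lam$ it is
trivial. Before truncation, $\tilde s$ is a rational function of $(t,e^t)$
of degree $\leq C(N_1+1)$. A nonzero real polynomial in $(t,e^t)$ of degree
$n$ has fewer than $(n+1)^2$ real zeros (\cite[Part V]{PS}). So the real and
imaginary parts of $\tilde s$ are monotone on each of $O(1)$ intervals, which
proves \eqref{appr}.

Now \eqref{ode} reads $ds_*/dt=f+\lam h$, where $f=2s_*+ts_*^2/4\pi^2$. The
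variation of $s_*$ on $I_n$ is thus $O(n)$, and that of $f$ is $O(n^2)$.
Divide each $I_n$ into $n^4$ equal intervals. In each of them choose a point
where $|s_*-\tilde s|$ is at most its mean over that interval. Call these
points $t_1>t_2>\cdots$. By \eqref{appr},
$\sum_i|s_*(t_i)-s_*(t_{i+1})|\les1$. On $L_i=[t_{i+1},t_i]$,
\[
\int_{L_i}|f|dt\leq|s_*(t_i)-s_*(t_{i+1})|+\int_{L_i}\lam|h|dt
+|L_i|\,{\rm Var}_{L_i}f .
\]
The last terms add up to $O(\sum n^{-4}n^2)$. Hence
$\int_{-\infty}^0|f|dt\les1$, and the proof is complete.
\end{proof}

\subsection{Causality}

In this subsection and in Section 4 the frequency is written $\mu\lam$ with
$\frac14\leq\lam\leq4$, and $e_\w=e^{i\mu\lam\w\cdot z}$. Put
$\nu=\frac{m+1}2+\ep$ and $\kappa=\frac m2+1+2\ep$. For a function
$f(\lam,z)$, let $[f]$ be the infimum of $\|\la\mu z\ra^\kappa B\|_2$ over
all $B(z)$ such that
\[
|\pa_\lam^jf(\lam,z)|\leq\la\mu z\ra^jB(z),\qquad0\leq j\leq m+2 .
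\]
Note that $\az^{\kappa+2}V\in L^2$. Let $D_\mu=\mu^{-3/2}$ if $m=3$, and
$D_\mu=\mu^{-2}$ if $m\geq4$.

\begin{lemma}\label{causal}
The integral $I(\tau)=\int\chi(\lam)e^{i\lam\tau}(f,G(\mu\lam)g)d\lam$
satisfies
\[
|I(\tau)|\les\la\tau_+\ra^{-\nu}\times\begin{cases}
\mu^{-2}[f][g]&\text{in general},\\
D_\mu[f]&\text{if }g=Ve_\w,\\
\mu^{2-m}&\text{if }f=Ve_{\w'},\ g=Ve_\w .\end{cases}
\]
Moreover, $\|\int\chi(\lam)e^{i\lam\tau}G(\mu\lam)g\,d\lam\|_2\les\mu^{-2}[g]$.
\end{lemma}
\begin{proof}
For small $\eta>0$ and real $E$, let
\[
n(E,\tau)=\int\chi(\lam)e^{i\lam\tau}(E-\mu^2(\lam+i\eta)^2)^{-1}d\lam .
\]
We claim that $|n|\leq C\mu^{-2}\la\tau_+\ra^{-\nu}$. If
$E/\mu^2\notin[\frac19,9]$, this follows by integration by parts.
Otherwise write $E=\mu^2k^2$ with $k>0$. Then
\[
n=i\mu^{-2}\int_0^\infty e^{-itk-\eta t}
\int\frac{\chi(\lam)e^{i\lam(\tau+t)}}{k+\lam+i\eta}d\lam\,dt ,
\]
and the inner integral decreases rapidly in $\tau+t$. The claim follows.
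By the spectral theorem, the same bound holds for $\|n(H,\tau)\|$ in $L^2$.

Take $\tilde\chi\in C_0^\infty((\frac14,4))$ equal to $1$ on the support of
$\chi$, and write $\tilde\chi f=\int e^{i\lam t}f_t\,dt$. By interpolation,
$\|\tilde\chi f(\cdot,z)\|_{H^\kappa(\R)}\leq C\la\mu z\ra^\kappa B(z)$. Since
$\kappa>\nu+\frac12$, this gives $\int\la t\ra^\nu\|f_t\|_2dt\leq C[f]$. The
same holds for $g$. By the limiting absorption principle, $I(\tau)$ is the
limit as $\eta\to0$ of $\iint(f_t,n(H,\tau+t+t')g_{t'})dt\,dt'$. This proves
the general bound, and the last statement is proved in the same way. Since
$[Ve_\w]\les1$, the proof is finished for $m\geq4$.

Let $m=3$ and $\theta=\zeta(\mu|z|)$. Then
\[
G(\mu\lam)Ve_\w=\theta e_\w+G(\mu\lam)h_\w,\qquad
h_\w=[\Delta,\theta]e_\w+(1-\theta)Ve_\w ,
\]
where $[\theta e_\w]\les\mu^{-3/2}$ and $[h_\w]\les\mu^{1/2}$. The argument
above, with $G$ replaced by the identity, bounds the contribution of
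$(f,\theta e_\w)$ by $\la\tau\ra^{-\nu}[f][\theta e_\w]$. This gives the second
bound. For the third, write
\[
(Ve_{\w'},GVe_\w)=(Ve_{\w'},\theta e_\w)+(\theta e_{\w'},h_\w)
+(h_{\w'},Gh_\w).
\]
All $\lam$-derivatives of the first term are $O(1)$. The other two terms
contribute $O(\mu^{-1}\la\tau_+\ra^{-\nu})$.
\end{proof}

For $i=0,1$ define
\[
k_{i,\mu}(\tau)=\int\chi(\lam)e^{i\lam\tau}S_i(\mu\lam,\w,\w')d\lam,\qquad
k_{i,\mu}^*=|k_{i,\mu}|*\la\cdot\ra^{-2m}.
\]

\begin{corollary}\label{kmu}
Uniformly in $\w,\w'$, we have
$k^*_{i,\mu}(\tau)\les\la\tau_+\ra^{-\nu}$ and
\begin{equation}\label{kS1}
\sum_{\mu\leq1}\int\la\tau_+\ra^{\frac{m-1}2}k^*_{1,\mu}(\tau)d\tau\les1 .
\end{equation}
There are $v_\mu\geq0$ with $\sum v_\mu\les1$ such that
\begin{equation}\label{kS0}
\|k_{0,\mu}\|_1+\|k_{0,\mu}'\|_1\les1,\qquad
\int_{|\tau|>R}|k_{0,\mu}|d\tau\les v_\mu+R^{-1/2}\quad(R\geq1).
\end{equation}
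\end{corollary}
\begin{proof}
The pointwise bound is the third case of Lemma \ref{causal}. Let $v_\mu$ be
the variation of $S_0$ on $[\mu/2,2\mu]$. Apply Lemma \ref{hardy} to
$\chi(\lam)(S_0(\mu\lam)-S_0(\mu))$. Together with Bernstein's inequality
for $k'_{0,\mu}$, this gives \eqref{kS0}.

For \eqref{kS1} we may replace $k^*_{1,\mu}$ by $|k_{1,\mu}|$. Take
$R=\mu^{-1/(2m+2)}$. By Proposition \ref{BV}, $|k_{1,\mu}|\les\mu^{1/2}$, so
the range $|\tau|\leq R$ contributes $O(\mu^{1/4})$. The range $\tau>R$
contributes $O(R^{-\ep})$. By Lemma \ref{hardy}, the range $\tau<-R$
contributes $O({\rm Var}_{[\mu/2,2\mu]}S_1+\mu^{1/2}+R^{-1/2})$. All these
bounds are summable in $\mu$.
\end{proof}

\section{Proof of Theorem \ref{main} for $1\leq p\leq2$}

By interpolation with $L^2$, it suffices to prove the two statements for
$p=1$. We use $Z_\mu=Z^{(1)}_\mu$, whose kernel is
\[
Z_\mu(x,y)=\mu^m\int\chi(\lam)\lam^{m-1}
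\{G_0(\mu\lam)VG(\mu\lam)VJ(\mu\lam(\cdot-y))\}(x)\,d\lam .
\]
Throughout, $X=\mu|x|$, $Y=\mu|y|$ and
$\eta(x)=\ax^{2-m}\la X\ra^{\frac{m-3}2}$.

\subsection{Separation of the main term}

We first remove the part $|w|\leq1$ of the kernel $G_0(\mu\lam,w)$. For
fixed $|w|\leq1$ we have
\[
[\lam^{m-1}G_0(\mu\lam,w)Ve^{\mp i\lam Y}J_\pm(\mu\lam(\cdot-y))]\les|w|^{2-m}.
\]
The last statement of Lemma \ref{causal} and $V\in L^2$ show that this part
of $Z_\mu(\cdot,y)$ has $L^1$ norm $\les\mu^{m-2}$.

For the rest, define $f_x$ and $g_y^\pm$ by
\begin{align*}
V(z)1_{|x-z|>1}G_0(\mu\lam,x-z)
&=e^{i\lam X}\{1_{|x|>1}(\mu\lam)^{m-2}a(\lam X)Ve_{-\hat x}+f_x\},\\
V(z)J_\pm(\mu\lam(z-y))
&=e^{\pm i\lam Y}\{b_\pm(\lam Y)Ve_{\mp\hat y}+g_y^\pm\}.
\end{align*}

\begin{lemma}\label{err}
$[f_x]\les\eta(x)\ax^{-1}$ and $[g_y^\pm]\les\mu\la Y\ra^{-\frac{m+1}2}$.
\end{lemma}
\begin{proof}
Where $|x|\geq2\az$, we have $|x-z|-|x|+\hat x\cdot z=O(|z|^2/|x|)$. Also,
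$a(\mu\lam|x-z|)-a(\lam X)$ and its $\lam$-derivatives are
$O(\alpha(X)|z|/|x|)$. In this region $f_x$ has the majorant
$B=C|V|\az^2\eta(x)\ax^{-1}$.

Where $|x|<2\az$, we take
$B=C|V|(\la x-z\ra^{-\frac{m-1}2}+\ax^{-\frac{m-1}2})$. Over this region
\[
\|\az^\kappa B\|_2\les\ax^{\kappa-\delta+\frac12}\leq\ax^{-\frac{m+3}2},
\qquad
\la\mu z\ra^\kappa\leq C(\la X\ra/\ax)^{\frac{m-3}2}\az^\kappa .
\]
This proves the first bound.

If $Y\leq1$, or where $|z|\leq|y|/2$, the same expansion shows that
$g_y^\pm$ has the majorant $C\mu|V|\az^2\la Y\ra^{-\frac{m+1}2}$. If $Y>1$
and $|z|>|y|/2$, we take
$B=C|V|((\mu|z-y|)^{-\frac{m-1}2}+Y^{-\frac{m-1}2})$. Over this region
$\|\az^\kappa B\|_2\les\mu^{-\frac{m-1}2}|y|^{-\frac{m+3}2}
\leq\mu Y^{-\frac{m+1}2}$.
\end{proof}

Insert the two decompositions into $Z_\mu$. The pairing of the two plane
waves gives the main term
\begin{equation}\label{Z0}
Z^0_\mu(x,y)=1_{|x|>1}\mu^m\sum_\pm\int\chi(\lam)\lam^{m-1}
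a(\lam X)b_\pm(\lam Y)e^{i\lam(X\pm Y)}S(\mu\lam,\hat x,\mp\hat y)d\lam .
\end{equation}
Let $R_{1,\mu}$, $R_{2,\mu}$ and $R_{3,\mu}$ be the terms that pair
$Ve_{-\hat x}$ with $g_y^\pm$, $f_x$ with $Ve_{\mp\hat y}$, and $f_x$ with
$g_y^\pm$. By Lemmas \ref{causal} and \ref{err},
\begin{equation}\label{R}
\begin{aligned}
|R_{1,\mu}|&\les\mu^{m+1}D_\mu\,\eta(x)
\la Y\ra^{-\frac{m+1}2}\la(X-Y)_+\ra^{-\nu},\\
|R_{2,\mu}|&\les\mu^mD_\mu\,\eta(x)\ax^{-1}
\la Y\ra^{-\frac{m-1}2}\la(X-Y)_+\ra^{-\nu},\\
|R_{3,\mu}|&\les\mu^{m-1}\eta(x)\ax^{-1}
\la Y\ra^{-\frac{m+1}2}\la(X-Y)_+\ra^{-\nu}.
\end{aligned}
\end{equation}
Since $\nu>\frac{m+1}2$, integration in $x$ gives
\[
\sup_y\|R_{i,\mu}(\cdot,y)\|_1\les\mu^{m-1}D_\mu\leq\mu^{1/2},\qquad i=1,2,3 .
\]
Thus only $\sum_\mu Z^0_\mu$ remains.

\subsection{The part $S_1$, and the case $m\geq5$}

The part of \eqref{Z0} that contains $S_i$ is bounded by
\begin{equation}\label{Z0b}
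C\mu^m\alpha(X)\la Y\ra^{-\frac{m-1}2}\sum_\pm k^*_{i,\mu}(X\pm Y),
\end{equation}
with $(\w,\w')=(\hat x,\mp\hat y)$. We have
$X^{m-1}\alpha(X)\leq C\la Y\ra^{\frac{m-1}2}\la(X\pm Y)_+\ra^{\frac{m-1}2}$.
For fixed $y$ and $\hat x$, we integrate \eqref{Z0b} in the radial variable
and sum over $\mu$ by \eqref{kS1}. Then we integrate over $\hat x$. It
follows that the part with $S_1$ has norm $\les1$ in $L^1$. This proves (1)
for $m\geq5$.

\subsection{The part $S_0$ for $m=3,4$}

Let $r(y)$ be the power of $2$ with $r(y)\leq|y|<2r(y)$.

Where $|x|\geq4r(y)$, we have $X\pm Y\geq X/2$. The sum of \eqref{Z0b} over
$\mu$ is then $\les\sum_\mu\mu^m\alpha(X)\la X\ra^{-\nu}\les|x|^{-m}$. So this
region defines an operator of weak type $(1,1)$.

Where $|x|<4r(y)$, we replace $a$ and $b_\pm$ by their leading terms
\eqref{lead}. If $Y\leq1$, the old and the new kernel both have $L^1_x$ norm
$\les Y$, because $k^*_{0,\mu}\les1$. If $Y\geq1$, their difference is
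\[
\les\mu^m(XY)^{-\frac{m-1}2}(X^{-1}+Y^{-1})\sum_\pm k^*_{0,\mu}(X\pm Y),
\]
which has $L^1_x$ norm $\les Y^{-1}$ by \eqref{kS0}. Both bounds are
summable in $\mu$. Apart from constants and the factor $1_{|x|>1}$, we are
left with the kernels
\begin{equation}\label{CZ}
1_{|x|<4r(y)}(|x||y|)^{-\frac{m-1}2}{\mathcal K}(|x|\pm|y|),\qquad
{\mathcal K}(\tau)=\sum_\mu\mu k_{0,\mu}(\mu\tau).
\end{equation}

The Fourier transform of ${\mathcal K}$ is $O(1)$. For $t>0$, \eqref{kS0}
gives
\begin{multline*}
\int_{|\tau|>2t}|{\mathcal K}(\tau\pm t)-{\mathcal K}(\tau)|d\tau
+\int_{t<|\tau|<4t}|{\mathcal K}|d\tau\\
\les\sum_{\mu t\geq1}(v_\mu+(\mu t)^{-1/2})+\sum_{\mu t<1}\mu t\les1 .
\end{multline*}
The bound for the second integral shows that the part $|x|<r(y)/2$ of
\eqref{CZ} is bounded in $L^1$. The bound for the first is H\"ormander's
condition. Hence convolution with ${\mathcal K}$ is of weak type $(1,1)$ on
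$\R$, with constant $\les1$ (\cite{Gr}).

Let $u_j$ be the restriction of $u$ to $\{r(y)=2^j\}$, and put
$g_j(t)=t^{\frac{m-1}2}\int_\Sigma u_j(t\w)d\w$ for $t>0$. Then
$\|g_j\|_{L^1(\R)}\leq C2^{-j\frac{m-1}2}\|u_j\|_1$. The remaining part of
\eqref{CZ} maps $u_j$ to
\[
|x|^{-\frac{m-1}2}\int_0^\infty{\mathcal K}(|x|\pm t)g_j(t)dt,\qquad
2^{j-1}\leq|x|<2^{j+2}.
\]
This exceeds $A$ in modulus on a set of measure
\[
\les2^{j(m-1)}\,\frac{\|g_j\|_{L^1(\R)}}{2^{j\frac{m-1}2}A}
\les\frac{\|u_j\|_1}A .
\]
The annuli have bounded overlap, so we may sum over $j$. This completes the
proof of (1).

\section{Proof of Theorem \ref{main} for $p>2$}

\subsection{Lower bound and finiteness of $K_q$}

Let $h_x=e^{-H/M}(x,\cdot)$, so that $\|h_x\|_{p'}\les1$ by \eqref{heat}. Then
\[
e^{-|\xi|^2/M}\,\overline{\ph(x,\xi)}={\mathcal F}(W^*h_x)(\xi).
\]
By the Hausdorff--Young inequality,
$\|\ph(x,\cdot)\|_{L^p(|\xi|\leq1)}\les\|W\|_{p\to p}$, uniformly in $x$. For
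$|\xi|\geq1$ we have $\|\ph(\cdot,\xi)\|_{\Yg_0}\les1$ by \eqref{norm} and
\eqref{PQ}. Minkowski's inequality now gives $K_p\les1+\|W\|_{p\to p}$.

Next fix $V$ and let $\lam\to0$. If $m\geq5$, then
\[
Q^{-1}=U+vG_0(0)v+\lam^2vH_0^{-2}v+o(\lam^2),
\]
and $vH_0^{-2}v$ is positive definite on the finite dimensional kernel of
$U+vG_0(0)v$. Taking the Schur complement, we see that $\lam^2\|Q\|$ is
bounded. So is $\lam^2\Phi$, and $K_q<\infty$ for $q<m/2$.

If $m=3$, we use the Jensen--Kato expansion (\cite{JK}; see
\cite[Theorem 2.1]{Y15}). It says that $\lam(P-\lam^{-2}P_0V)$ is bounded
on $L^2_{-s}$ for $3/2<s<\delta-3/2$, where $P_0$ is the projection onto
$\ker H$, and that $P_0V1=0$. We take $s=3$ and write $e_\w=1+(e_\w-1)$. Then
$\lam\|\ph(\cdot,\lam\w)\|_{L^2_{-3}}$ is bounded. So is $\lam\Phi$, by
$\ph=e_\w-G_0V\ph$. Hence $K_q<\infty$ for $q<3$.

\subsection{Upper bound for $p>m/(m-2)$}

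Assume that $K_q<\infty$. We write $A\lea B$ for
$A\leq C((M+K_q)\ell)^NB$, and we return to $e_\w=e^{i\lam\w\cdot z}$.

\begin{lemma}\label{Q}
$\lam^2\|Q(\lam)\|\les(1+K_q)^{2q/(q-2)}$ for $\lam\leq2$.
\end{lemma}
\begin{proof}
Put $E=\lam^2$ and $y(E)=\|Q(\lam)\|$. By \eqref{k2},
$\|\pa_\lam Q\|\les|\beta|\|Qv\|_2^2+\lam y^2$. If $m=3$, then
$v=v\bar e+O(\lam)$ and \eqref{opt} give
$\|Qv\|_2^2\les y/\lam+\lam^2y^2$. So in every dimension
\[
|dy/dE|\les\ell y^2\quad\text{wherever }y\geq1/E .
\]

Fix $E_0\leq4$. Let $\eta=cE_0(1+K_q)^{-2q/(q-2)}$ and
$I=[E_0-\eta,E_0+\eta]$, where $c\leq\frac12$ is chosen below. Suppose that
$y_0=y(E_0)\geq C_1M^{N_1}/\eta$, with $C_1$ and $N_1$ large. By the
differential inequality, $y\geq y_0/2$ on a subinterval of
$[E_0,E_0+\eta/2]$ of length $\gtrsim1/(\ell y_0)$. On this subinterval
$Q+UC_IU=O(1/\eta)$, and so $\|C_I\|\geq y_0/4$. Lemma \ref{weak},
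\eqref{planch} and H\"older's inequality give
\[
\ell^{-1}\les{\rm Tr}\,(v1_I(H)v)\les K_q^2\eta^{1-2/q}\leq(cE_0)^{1-2/q}.
\]
Since $\ell E_0^{1-2/q}$ is bounded, this is false for a suitable
$c=C^{-1}M^{-N}$. Hence $y_0\les1/\eta$.
\end{proof}

Let $\Psi(\lam)=1+\|P\Gamma\|_{L^2(\Sigma)\to\Yg_0}$. H\"older's inequality,
\eqref{PQ}, \eqref{opt} and Lemma \ref{Q} give
\begin{equation}\label{Psi}
\int_{1/2}^2\Psi(\mu\lam)d\lam\les1+K_q\mu^{-m/q},\qquad
\|P\|_{\Yg_j\to\Yg_j}\lea\lam^{-2},\qquad\Psi^2\lea\lam^{-m}.
\end{equation}

\begin{lemma}\label{der}
If $E=E_y^\pm$ or $E=e_\w$, then $\|\vt^j(PE)\|_{\Yg_j}\lea\Psi$ for
$0\leq j\leq d$ and $\lam\leq2$.
\end{lemma}
\begin{proof}
Call $f$ \emph{$j$-admissible} if $\|f\|_{\Yg_j}\lea\Psi$ and
\[
f=\Gamma g+\lam^2\tilde f,\qquad\|g\|_{L^2(\Sigma)}\lea1,\quad
\|\tilde f\|_{\Yg_d}\lea\Psi .
\]
The constant $1=\bar e+O(\lam^2|z|^2)$ is $0$-admissible. More generally,
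an affine function of $\lam z$ with bounded coefficients has the form
$\Gamma g+O(\lam^2|z|^2)$ with $g$ bounded.

As a function of $\lam z$, $\vt^jE$ has bounded derivatives up to order two
on $|\lam z|\leq1$. On $|\lam z|\geq1$ we have
$\la\lam z\ra^d\leq C\lam^2\az^d$. Taylor's formula, together with the
pointwise bound for $\vt^jE_y^\pm$ in Section 2.3, shows that $\vt^jE$ is
$j$-admissible.

Let $f$ be $j$-admissible. By \eqref{Psi}, $\|Pf\|_{\Yg_d}\lea\Psi$. Then
$Pf=f-G_0VPf$ gives $\|Pf\|_{\Yg_j}\lea\Psi$. If $m=3$, we also have
\[
(1,Tf)=(\bar e,T\Gamma g)+(T(1-\bar e),\Gamma g)+\lam^2(T1,\tilde f).
\]
By Proposition \ref{BV} and \eqref{Psi}, these three terms are
$\lea\lam^{-1}$, $\lea1$ and $\lea\lam^2\Psi^2\lea\lam^{-1}$. In every
dimension, \eqref{k3} and Lemma \ref{map} now show that $(\vt^iG_0)VPf$ is
$(i+j)$-admissible for $1\leq i\leq d-j$.

By \eqref{PQ}, $\vt^j(PE)$ is a linear combination of terms
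\[
P(\vt^{i_1}G_0)VP\cdots(\vt^{i_r}G_0)VP\,\vt^{j'}E,\qquad
i_1+\dots+i_r+j'=j,\quad i_1,\dots,i_r\geq1 .
\]
The lemma follows by induction on $r$.
\end{proof}

We apply Lemma \ref{smooth} with $n=m+1$. For $q>p>m/(m-2)$ it gives
\[
\|Z^{(n)}_\mu\|_{p\to p}\leq C(M+K_q)^N\la\log\mu\ra^N
(\mu^{m-2-m/q}+\mu^{m/p-m/q}),
\]
which is summable over $\mu\leq1$. This proves (2) for $m\geq4$, and for
$m=3$ and $p>3$. The case $m=p=3$ follows by interpolation with $L^2$.

\subsection{Upper bound for $m=3$ and $2<p<3$}\label{s53}

We use the decomposition of Section 4.1, in which now $\eta(x)=\ax^{-1}$.
The kernel of $G_0$ is locally square integrable, so we may include its
part $|x-z|\leq1$ in $f_x$. The proof of Lemma \ref{err} then gives a
majorant $B$ for $f_x$ with $\|\az^\kappa B\|_2\les\ax^{-2}$, and \eqref{R}
remains valid. The homogeneous kernel
\[
{\mathcal H}(x,y)=\{|x||y|\max(|x|,|y|)\}^{-1}
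\]
is bounded in $L^p(\R^3)$ for $3/2<p<3$, by Schur's test with the weight
$|y|^{-3/p}$.

By \eqref{R}, $|R_{1,\mu}|\les\mu^{1/2}{\mathcal H}$ and
$|R_{3,\mu}|\les\mu^2\ax^{-2}\la Y\ra^{-2}$. The second kernel has norm
$O(\mu^{3/p-1})$. Both bounds are summable in $\mu$.

In $R_{2,\mu}$ we write $GVe_\w=e_\w-Pe_\w$ and integrate by parts once. The
function $f_x$ is $O(\ax^{-2})$ in $L^2_{\gamma+1}$, and $\pa_\lam f_x$ is
$O(\ax^{-2})$ in $L^2_\gamma$. Lemma \ref{der} and \eqref{Psi} give
\[
|R_{2,\mu}(x,y)|\leq C(M+K_q)^N\la\log\mu\ra^N\mu^{3-3/q}
\ax^{-2}\la Y\ra^{-1}\la X-Y\ra^{-1}.
\]
The $L^{p'}_y$ norm of $\la Y\ra^{-1}\la X-Y\ra^{-1}$ is at most
$C\mu^{-3/p'}\la X\ra^{1-2/p}$, and $\ax^{-1-2/p}\in L^p$. Hence
\[
\|R_{2,\mu}\|_{p\to p}\leq C(M+K_q)^N\la\log\mu\ra^N\mu^{3/p-3/q},
\]
which is summable.

In the main term \eqref{Z0} we replace $b_\pm(\rho)$ by $c_\pm/\rho$. This
affects only the terms with $Y\leq2$. By Corollary \ref{kmu}, the total
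error is
\[
\les\sum_{\mu|y|\leq2}\mu(|x||y|)^{-1}\la X\ra^{-2}\les{\mathcal H}(x,y).
\]
What remains is a linear combination of the kernels
$1_{|x|>1}(|x||y|)^{-1}{\mathcal K}_{\hat x,\mp\hat y}(|x|\pm|y|)$, where
\[
{\mathcal K}_{\w,\w'}(\tau)=\int e^{i\lam\tau}
\sum_\mu\chi(\lam/\mu)S(\lam,\w,\w')d\lam .
\]
By Proposition \ref{BV}, the multiplier in this integral has variation
$\les1$. So convolution with ${\mathcal K}_{\w,\w'}$ is a superposition of
Fourier projections onto half lines, of total mass $\les1$. These
projections are uniformly bounded in $L^p(\R,|r|^{2-p}dr)$, because
$|r|^{2-p}$ is an $A_p$ weight for $3/2<p<3$ (\cite{Gr}). We apply this to
the function $r\mapsto ru(r\w')$, $r>0$, and use Minkowski's inequality in
$\w'$. This gives $\|\sum_\mu Z^0_\mu\|_{p\to p}\les1$, and Theorem
\ref{main} is proved.

\end{document}
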